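\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ann}{\mathbb A}
\newcommand{\s}{\mathbf s}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}
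\newcommand{\CFL}{\mathrm{CFL}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Knot lattice homology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the knot lattice complex of a negative definite plumbing
graph with a distinguished vertex is filtered chain homotopy equivalent,
over $\Z[U]$, to the knot Floer complex of the corresponding knot. In
particular, N\'emethi's conjecture identifying lattice homology with
Heegaard Floer homology holds in its original form, with integer
coefficients. In this generality both statements were known modulo $2$.
The argument applies to plumbed links in rational homology spheres, definite
or not, and makes no use of the link surgery formula.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $G$ be a negative definite plumbing tree or forest of spheres, and let
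$Y_G$ be the boundary of the plumbed 4-manifold $X_G$. Two graded
$\Z[U]$-modules are attached to a spin$^c$ structure $\s$ on $Y_G$. One is
the Heegaard Floer homology $\HF^-(Y_G,\s)$, defined by counting holomorphic
disks. The other is the lattice homology $\mathbb{HF}^-(G,\s)$, computed
from the intersection matrix of $G$ alone. N\'emethi \cite{Nem} constructed
the lattice theory over $\Z$ and conjectured that the two agree.

Each theory has a refinement for knots. If $\Gamma_{v_0}$ is a tree with one
unframed vertex $v_0$ and $G=\Gamma_{v_0}-v_0$, then $v_0$ determines a knot
$L_{v_0}\subset Y_G$. The knot gives an Alexander filtration $A$ on the
Floer complex $\CF^-(Y_G,\s)$ \cite{OSknot}, and the vertex gives one on the
lattice complex $\mathbb{CF}^-(G,\s)$ \cite{OSSknot}.

N\'emethi proved his conjecture for almost rational graphs \cite{Nem},
building on \cite{OSplumb}. The later results we build on have coefficients
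in $\F=\Z/2\Z$. Ozsv\'ath, Stipsicz and Szab\'o treated graphs with two bad
vertices \cite{OSSss}, and identified the two knot complexes when all
components of $G$ are rational \cite{OSSL}. Zemke \cite{Zem} proved the
conjecture over $\F$ for all trees, and Borodzik, Liu and Zemke \cite{BLZ}
extended his theorem to plumbed knots and links in rational homology
spheres. The last two proofs rest on the link surgery formula \cite{MO} and
its bordered refinement \cite{ZemB}, which are developed over $\F$. An
equivalence modulo $2$ says nothing about odd torsion, or about the order of
$2$-torsion, and to our knowledge the integral conjecture has remained open.
Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Gamma_{v_0}$ be a tree with a distinguished vertex $v_0$ such that
$G=\Gamma_{v_0}-v_0$ is negative definite. For every spin$^c$ structure
$\s$, the lattice complex $(\mathbb{CF}^-(G,\s),A)$ and the Floer complex
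$(\CF^-(Y_G,\s),A)$ of $(Y_G,L_{v_0})$ are filtered chain homotopy
equivalent as Maslov graded complexes over $\Z[U]$.
\end{thm}

Since both complexes are free, we get:

\begin{cor}
The knot lattice complex and the knot Floer complex are equivalent with
coefficients in any commutative ring, in particular in $\Q$ and in
$\Z/p\Z$ for every prime $p$. \qed
\end{cor}

Forgetting the filtration proves N\'emethi's conjecture.

\begin{thm}\label{thm:closed}
For every negative definite plumbing forest $G$ and every $\s$ there is an
isomorphism $\HF^-(Y_G,\s;\Z)\cong\mathbb{HF}^-(G,\s;\Z)$ of Maslov graded
$\Z[U]$-modules. Dually, $\HF^+(-Y_G,\s;\Z)$ is the direct sum of the
suitably regraded lattice cohomology groups $\mathbb H^q(G,\s;\Z)$.
\end{thm}

Neither definiteness nor the restriction to knots is essential. Throughout
the paper $\Gamma$ is a tree whose vertex set is a disjoint union
$V\sqcup A$. The $n$ vertices in $V$ are framed. Those in $A\neq\emptyset$
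are unframed and pairwise non-adjacent. We assume that the intersection
matrix $\Lambda$ of $G=\Gamma-A$ is invertible over $\Q$. The vertices in
$A$ define a link $L\subset Y_G$. Its link Floer complex $\CFL(Y_G,L,\s)$
and the link lattice complex $\LL(\Gamma,\s)$ of Section~\ref{sec:lattice}
are multigraded complexes over $S=\Z[P_a,Q_a: a\in A]$.

\begin{thm}\label{thm:links}
There is an $S$-linear quasi-isomorphism
$\CFL(Y_G,L,\s)\to\LL(\Gamma,\s)$ preserving all absolute gradings.
\end{thm}

The proof has two steps. In Section~\ref{sec:hf} we put a long chain of
basepoints along each component of the surgery link. This turns the Floer
complex of $S^3$ into a complex of line bundles on a toric scheme, and a
closest point argument shows that its cohomology computes $\CFL(Y_G,L)$ in
any prescribed range of degrees. In Section~\ref{sec:compare} we factor this
complex, using triangle maps, into one explicit sheaf for each edge of
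$\Gamma$. The product of these sheaves computes the lattice complex. We never
have to evaluate the sign of a holomorphic curve.

Several ingredients have precedents. The small triangles are those of the
large surgery theorem \cite{OSknot}, and finger moves like ours occur in
Hedden's diagrams for cables \cite{Hed}. The localizations defining the toric
scheme parallel Zemke's surgery algebra, and the factorization takes the
place of his connected sum formula \cite{ZemB}. Local systems of infinite
rank are used for a related purpose in \cite{ZemGen}. We do not treat graphs
with $\det\Lambda=0$.

\section{Heegaard Floer homology}
\label{sec:hf}

We first list the facts we use. A \emph{curve system} on a closed oriented
surface $\Sigma$ is a set of disjoint simple closed curves whose
complementary components are planar and are indexed by the vertices of
$\Gamma$. The basepoints of our diagrams are grouped into \emph{clusters},
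also indexed by the vertices. For every curve system in a diagram, the
$v$-th cluster lies in the $v$-th component. Each basepoint carries a
variable.

\smallskip\noindent
\textbf{(H1)} (Alishahi--Eftekhary \cite[Sections 5, 6, 8]{AE}; see \cite{AM}
for canonical orientations.) The moduli spaces of an admissible
multi-diagram have coherent orientations in which each complementary
component, viewed as a boundary degeneration, counts $+1$. They give Floer
complexes over $\Z$, and triangle maps which are chain maps, associative up
to homotopy. The homotopy type of the complex is invariant under Heegaard
moves missing the basepoints. For systems related by isotopies and
handleslides, multiplication by the top generator is a homotopy equivalence.
The products of the variables in the different clusters act by homotopic
maps.

If a pair of systems presents a rational homology sphere, its periodic
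domains are spanned by the complementary components. Its orientation is then
unique up to equivalence.

\smallskip\noindent
\textbf{(H2)} Adding a free basepoint with variable $U'$ replaces a complex
$C$ by the mapping cone of $U'-U$ on $C[U']$, where $U$ is the product of
the variables of an old cluster. In particular the homotopy type over the
old variables does not change. This is \cite[Proposition~6.5]{OSlinks} over
$\F$. Over $\Z$ it is the stabilization formula of \cite[Section~7]{AE},
applied at an auxiliary basepoint, with that basepoint and one of the two
new ones given the variable $1$.

\smallskip\noindent
\textbf{(H3)} (\cite[Section~7]{OS4}, \cite{ZemGr}.) A choice $p$ of one
basepoint in each cluster gives a Maslov grading $\gr_p$. We normalize it so
that the generator of $\HF^-(S^3,p)\cong\Z[U]$ has grading $0$. Suppose that
a triple presents a 2-handle cobordism $W$ between rational homology
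spheres, with top generator $\Theta$. Then for $\psi\in\pi_2(\x,\Theta,\y)$,
\[
\gr_p(\y)-\gr_p(\x)=2n_p(\psi)-\ind(\psi)+
\tfrac14\big(c_1(\s_p(\psi))^2-2\chi(W)-3\,\mathrm{sign}(W)\big).
\]
Replacing a point of $p$ by another point of its cluster changes
$\s_p(\psi)$ by the Poincar\'e dual of the surface in $W$ determined by the
two points.

\smallskip
The complex $\CFL(Y_G,L,\s)$ is defined with two basepoints
$p_a(0),p_a(1)$ on each component, with variables $P_a,Q_a$. The spin$^c$
structure refers to the points $p_a(0)$. Each $\eps\in\{0,1\}^A$ selects
basepoints $p_a(\eps_a)$, hence a grading $\gr_\eps$, which $P_a$ lowers by
$2(1-\eps_a)$ and $Q_a$ lowers by $2\eps_a$. The \emph{mean grading} is the
average of $\gr_{(0,\dots,0)}$ and $\gr_{(1,\dots,1)}$. Each variable lowers
it by one.

\subsection{Chains of basepoints}
\label{ss:sheaves}

Fix a large integer $N$. Put $I_v=[-N,N]$ for $v\in V$ and $I_v=[0,1]$ for
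$v\in A$. Divide the box $B=\prod_v I_v$ into unit cubes
$\sigma=\prod\sigma_v$ of all dimensions. The letter $j$ denotes an integer
point of $B$. Let $R=\Z[U_v^{\pm1},T_v^{\pm1}:v\in\Gamma]$. The monomial
$U^cT^b$ has \emph{degree} $-2\sum c_v$ and \emph{weight} $b$.

A function $f(j)=\sum_vf_v(j_v)$, with integer valued $f_v$, is called
\emph{separable}. For such $f$, let $\cO(f)_\sigma\subset R$ be spanned by
the monomials with
\[
c_v+b_vj_v+f_v(j_v)\geq0\qquad\text{for all $v$ and all $j\in\sigma$},
\]
and put $R_\sigma=\cO(0)_\sigma$. If $\sigma=\prod[j_v,j_v+1]$, then
$R_\sigma$ is the polynomial ring in
\[
P_v=U_v^{j_v+1}T_v^{-1},\qquad Q_v=U_v^{-j_v}T_v,\qquad\text{with }P_vQ_v=U_v.
\]
Passing to a face inverts some of these variables. So the rings $R_\sigma$
are the charts of a smooth toric scheme $\cX=\prod\cX_v$ over $\Z$, and
$\cO(f)$ is a line bundle on it.

By a \emph{sheaf} we mean a compatible family of differential
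$R_\sigma$-modules, graded by degree and weight, in which the module of a
face is the localization of the module of the cube. We work in the derived
category of such sheaves, and suppress overall shifts of degree. Cohomology
on $\cX$ is computed by the \v Cech complex
\begin{equation}\label{eq:cech}
\bigoplus_{\sigma\not\subset\partial B}\cN_\sigma .
\end{equation}
Here the $\sigma$-summand is shifted down by the codimension of $\sigma$,
and the signed sum of the restrictions to faces is added to the
differential. For $m\leq N$ let $\mathbf C_m(\cN)$ be this complex for the
smaller box $[-m,m]^V\times[0,1]^A$, restricted to the weights with $b_v=0$
for all $v\in V$. It is a complex over $S$.

Suppose now that the $v$-th cluster of a diagram $(\Sigma,\alpha,\beta)$
consists of points $p_v(k)$, $k\in I_v\cap\Z$, and write
$p(j)=\{p_v(j_v)\}_v$ and $\gr_j=\gr_{p(j)}$. Suppose that every periodic
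domain has constant multiplicity on each cluster, as it does for a rational
homology sphere. Fix a torsion spin$^c$ structure. There are then separable
functions $f^\x$, with $f^\x_v(0)=0$, such that
\[
n_{p_v(k)}(\phi)-n_{p_v(0)}(\phi)=f^\y_v(k)-f^\x_v(k)
\qquad\text{for }\phi\in\pi_2(\x,\y).
\]
They are unique up to adding a common function. Set
\[
\cC(\alpha,\beta)=\bigoplus_\x\cO(f^\x)\,\x,\qquad
\partial\x=\sum_{\y,\ \ind(\phi)=1}\#\widehat{\mathfrak M}(\phi)
\prod_vU_v^{n_{p_v(0)}(\phi)}\,\y .
\]
Holomorphic disks have nonnegative multiplicities at all the basepoints, so
this is a sheaf. For the same reason isotopies missing the basepoints induce
equivalences of sheaves, up to tensoring with some $\cO(f)$. On the cube
$\prod[j_v,j_v+1]$ the sheaf is the link Floer complex for the basepoints
$p_v(j_v),p_v(j_v+1)$. At a point $j$ it is $\CF^-(\alpha,\beta,p(j))$ with
Laurent variables adjoined.

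\subsection{A diagram for the plumbing}

Embed $\Gamma$ in $S^2$, and place a second point $o'_v$ next to each vertex
$o_v$. For all vertices $v$ except one vertex of $A$, let $s_v$ bound a
small disk containing $o_v$ and $o_v'$. For $a\in A$ put $p_a(0)=o'_a$ and
$p_a(1)=o_a$. For $v\in V$ attach a handle with feet at $o_v$ and $o'_v$,
and call the resulting surface $\Sigma$. Let $\mu_v$ be the belt circle of
the handle. Let $\gamma_v$ run once over the handle and close up inside
$s_v$. The system $\gamma$ consists of the $\gamma_v$ and the $s_v$.

For an edge $e$ let $c_e$ bound a thin neighbourhood of $e$, enclosing the
points $o_v$ at its ends and none of the $o'_v$. Let $D_e$ be a Dehn twist
along $c_e$, of either sign. Choose short arcs $\rho_v$ crossing $\gamma_v$
and missing $\mu_v$ and all $c_e$. Let $\alpha^0$ be obtained from $\gamma$
by twisting each $\gamma_v$ some number $k_v$ of times along $\mu_v$ and
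pushing it off $\rho_v$. Number the edges $e_1,\dots,e_r$ so that the first
$i$ of them always form a subtree, and put $\alpha^i=D_{e_i}\alpha^{i-1}$.

Isotope $\alpha^r$, away from the $\rho_v$ and the basepoints, to a system
$\alpha$ for which $(\alpha,\gamma)$ is weakly admissible. Choose thin annuli
$\Ann_v=\R/\Z\times[-2,2]$ with coordinates $(\theta,t)$, such that
$\gamma_v=\{t=1\}$, $\mu_v\cap\Ann_v=\{\theta=0\}$ and
$\rho_v\cap\Ann_v=\{\theta=\theta_*\}$, and such that $\alpha\cap\Ann_v$
consists of arcs on which $\theta$ is constant and nonzero. Finally push
each point of $\alpha\cap\mu_v$ along $\mu_v$ by a finger move, entering
$\Ann_v$ at $t=-2$ and stopping just after leaving it at $t=2$. We call
these points \emph{tips}. Nothing so far depends on $N$.

Now put $h(t)=N(2-|t|)$, the \emph{height} function. Let $\beta_v$ be
obtained from $\mu_v$ by replacing $\mu_v\cap\Ann_v$ by the spiral
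$\theta=h(t)$, with its corner rounded. The system $\beta$ consists of the
$\beta_v$ and of small Hamiltonian translates $s'_v$ of the $s_v$. For
$v\in V$ let
\[
p_v(k)=\big(\theta_*,(k-N)/N\big),\qquad -N\leq k\leq N .
\]
This point has height $N+k$. In the universal cover of $\Ann_v$, the lifts
of an $\alpha$-arc, of $\gamma_v$ and of the part of $\beta_v$ with $t>0$
bound triangles. We choose the direction of $\theta$ so that these are
triangles for the ordered triple $(\alpha,\gamma,\beta)$.

Let $L_\Gamma=\bigcup L_v\subset S^3$ be the connected sum of Hopf links
described by $\Gamma$.

\begin{lem}\label{lem:diagram}
For suitable $k_v$ and suitable signs of the $D_e$ the following hold, with
the basepoints of any top-dimensional cube.
\begin{enumerate}
\item $(\alpha^0,\beta)$ presents an unlink in $S^3$, and $(\alpha,\beta)$
presents $L_\Gamma$, with all linking numbers along edges equal to $1$.
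\item $(\alpha,\gamma)$ presents $(Y_G,L)$ with $n$ free basepoints. The
cobordism $W$ of $(\alpha,\gamma,\beta)$ is $X_G$ minus a ball, with
reversed orientation.
\item If $e$ joins $u$ and $v$, then $(D_e\beta,\beta)$ presents a link in a
ball in $\#^n(S^1\times S^2)$. It is the split union of a Hopf link, on the
components $u$ and $v$, and an unlink. The sign of the Hopf link does not
depend on the cube.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\in V$ the points $p_v(k)$ and $p_v(k+1)$ are joined by a subarc of
$\rho_v$ missing $\alpha$, and by an arc parallel to the spiral missing
$\beta$. The union of the two arcs is isotopic to $\gamma_v$. So for every
$k$ the component $L_v$ is the core of the $v$-th handle, and $\gamma_v$
determines its framing. For $\alpha^0$ these cores and the components $L_a$
form an unlink, and the framing is $\pm k_v$.

The curve $c_e$ bounds a disk in the $\beta$-handlebody which meets $L_v$
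once if $v\in e$, and not at all otherwise. Twisting by $D_e$ amounts to
$\pm1$ surgery on $c_e$, the successive curves being placed on successive
parallel copies of $\Sigma$. Together with the unlink, the $c_e$ form the
plumbing link of the tree obtained by subdividing each edge of $\Gamma$.
Blowing them down gives $L_\Gamma$. The signs of the twists adjust the
linking numbers, and then the $k_v$ adjust the framings. This proves (1) and
(2). The same argument, starting from the unlink presented by
$(\beta,\beta)$, proves (3).
\end{proof}

\subsection{A surgery theorem}

For any vertex $v$ of $\Gamma$ let $v^*\in H^2(X_G;\Z)$ take the value
$\mathrm{lk}(L_v,L_{v'})$ on $v'\in V$, and the framing of $v$ if $v'=v$.
For a characteristic vector $K$ and $j\in B$ put
\[
K_j=K+2\sum_{v\in\Gamma}j_vv^*,\qquad
q(K)=\tfrac14\big(K^2-2n-3\,\mathrm{sign}(\Lambda)\big).
\]
We say that a triangle in $(\alpha,\gamma,\beta)$ has \emph{class} $K$ if
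$c_1(\s_{p(0)}(\psi))=K$. By (H3) we then have $c_1(\s_{p(j)}(\psi))=K_j$;
the overall sign in this formula is our convention for orienting $L$. Since
$W$ has intersection form $-\Lambda$, (H3) gives
\begin{equation}\label{eq:shift}
\gr_j(\y)+q(K_j)+n=\gr_j(\x)+2n_{p(j)}(\psi)-\ind(\psi).
\end{equation}
We write $\eps$ for the $A$-coordinates of $j$. For $v\in V$ the whole
cluster lies in one region of $(\alpha,\gamma)$, so $\gr_j(\x)=\gr_\eps(\x)$,
and we may take $f^\x_v=0$.

Fix $K$ restricting to $\s$, independently of $N$. Two triangles of class
$K$ differ by disks. We can therefore normalize $\cC=\cC(\alpha,\beta)$ so
that
\[
n_{p_v(k)}(\psi)-n_{p_v(0)}(\psi)=f^\y_v(k)-f^\x_v(k)
\]
for all $\psi\in\pi_2(\x,\Theta,\y)$ of class $K$. Counting the triangles of
this class then defines a morphism $\cC(\alpha,\gamma)\to\cC$, and hence an
$S$-linear chain map
\[
\Psi\colon\CFL(\alpha,\gamma,\s)\longrightarrow\mathbf C_m(\cC).
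\]
Put $d_\y(j)=\gr_j(\y)+q(K_j)+n$. By \eqref{eq:shift} the function
$d_\y-2f^\y$ depends only on $\eps$. We grade the elements of
$\mathbf C_m(\cC)$ by
\begin{equation}\label{eq:grading}
\gr_\eps(U^cT^b\y)=d_\y(j)-2\sum_v\big(c_v+b_vj_v+f^\y_v(j_v)\big)
\end{equation}
minus the codimension of the cube, where $j$ is any point over $\eps$. These
gradings depend only on degree and weight, and $\Psi$ preserves them.

\begin{thm}\label{thm:surgery}
If $N$ is large and $m\in\{N-1,N\}$, then the mapping cone of $\Psi$ has no
homology in mean grading greater than $-N/4$.
\end{thm}

\begin{proof}
Below, $O(1)$ denotes a quantity bounded independently of $N$.

\emph{Generators.} A point of $\alpha\cap\beta_v$ in $\Ann_v$ has height
$\theta_0+N+i$ with $0<\theta_0<1$ and an integer \emph{position}
$-N\leq i<N$. Call it a \emph{left} point if $t<0$ and a \emph{right} point
if $t>0$. Given a generator $\x$ of $(\alpha,\gamma)$, in any spin$^c$
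structure, and a vector of positions $i=(i_v)_{v\in V}$, define a generator
$\x_i$ of $(\alpha,\beta)$ as follows. Replace the coordinate on $\gamma_v$
by the right point of position $i_v$ on the same $\alpha$-arc, and the
coordinate on $s_v$ by the nearest point of $s'_v$. As in the large surgery
theorem \cite[Section~4]{OSknot}, there is a small triangle $\psi(\x,i)$
from $\x$ to $\x_i$. It has index zero and a unique holomorphic
representative. It misses the basepoints, since in the annuli it lies in
$t>0$.

Every other generator is obtained from some $\x_i$ by changing some
coordinates in one of two ways.
\begin{itemize}
\item[(a)] Pass to the left point of the same height on the same arc. In the
cover of $\Ann_v$ the two points span a bigon. It goes from the left point to
the right point, because for $i_v<0$ it shares its corner at the right point
with the small triangle, and the picture is the same for all $i_v$. Its
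multiplicity at $p_v(k)$ is $\max(0,k-i'_v)$, for some
$i'_v\in\{i_v,i_v+1\}$. So $\gr_j$ changes by $1-2\max(0,j_v-i'_v)$.
\item[(b)] Pass from a right point of position $-N$ to the tip of its
finger. The two points span a bigon missing the basepoints, so $\gr_j$
changes by $\pm1$.
\end{itemize}

\emph{The classes of the small triangles.} Let $K(\x,i)$ be the class of
$\psi(\x,i)$, and let $1_v$ be the $v$-th unit vector. The
$\gamma$-boundaries of $\psi(\x,i)$ and $\psi(\x,i+1_v)$ differ by one copy
of $\gamma_v$. Hence, up to a disk class for $(\alpha,\beta)$, the two
triangles differ by a triply periodic domain representing the sphere $v$.
It follows that
\begin{equation}\label{eq:classes}
K(\x,i)=K(\x,0)+2\sum_{v\in V}\pm\, i_vv^*,
\end{equation}
with signs independent of $i$.

We claim that $K(\x,0)=O(1)$. By \eqref{eq:shift},
$\gr_0(\x_{1_v})-\gr_0(\x_0)=\mp K(\x,0)(v)+O(1)$. On the other hand, for a
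domain $\phi$ from $\x_0$ to $\x_{1_v}$, Lipshitz's index formula \cite{Lip}
shows that this difference is
\[
2n_{p(0)}(\phi)-\widehat\chi(\phi)-n_{\x_0}(\phi)-n_{\x_{1_v}}(\phi),
\]
where $\widehat\chi$ is the Euler measure. We may take $\phi$ independent of
$N$ outside the annuli. In each annulus its multiplicity is
$\kappa h(t)+O(1)$, where $\kappa$ is the coefficient of the corresponding
$\beta$-curve in $\partial\phi$. The Euler measure is $O(1)$, because the
annuli are flat and the spirals have total turning zero. In each annulus the
basepoint and the coordinates of $\x_0$ and $\x_{1_v}$ have height $N+O(1)$.
So the terms $\kappa N$ cancel, and the claim follows.

Consequently, for large $N$, each $\x$ in the spin$^c$ structure $\s$ has a
unique $i(\x)$ with $K(\x,i(\x))=K$, and $i(\x)=O(1)$. For other $\x$ there
is no such $i$. We call the generators $\x_{i(\x)}$ \emph{central}.

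\emph{The \v Cech complex.} Write $K'=K(\x,i)$, and let $K_\eps,K'_\eps$ be
$K_j,K'_j$ at the point $j=(0,\eps)$. Applying \eqref{eq:shift} to the small
triangle gives
\begin{equation}\label{eq:linear}
d_{\x_i}(j)=\gr_\eps(\x)+\tfrac14(K-K')\cdot(K_\eps+K'_\eps)
+\sum_{v\in V}j_v\,(K-K')(v),
\end{equation}
where the product is given by $\Lambda^{-1}$. By (a), (b) and
\eqref{eq:linear}, for every generator $\y$ and $v\in V$ the slopes of
$f^\y_v$ take one value or two consecutive integer values. So $f^\y_v$ is
monotone.

The set of $k\in[-m,m]$ with $c_v+f^\y_v(k)\geq0$ is therefore empty or an
interval containing an endpoint. In the \v Cech complex of $\cX_v$, the
monomial $U_v^{c_v}$ then spans an acyclic complex unless this interval is
everything, in which case it contributes a global section. Thus
$\mathbf C_m(\cC)$ is quasi-isomorphic to its subcomplex $C'$ of global
sections. This is a free $S[U_v:v\in V]$-module with one basis element
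$\widehat\y$ for each generator $\y$, and by \eqref{eq:grading}
\[
\gr_\eps(\widehat\y)=\min\{d_\y(j):j\in[-m,m]^V\times\{\eps\}\}.
\]

\emph{Non-central generators have low grading.} Suppose that $\y$ comes from
$\x_i$ and $K'\neq K$. By \eqref{eq:classes} the entries of
$\Lambda^{-1}K'$ are at most $2N+O(1)$ in absolute value. So (a), (b) and
\eqref{eq:linear} give
\[
\gr_\eps(\widehat\y)\leq O(1)+\big(N/2+O(1)-m\big)\sum_{v\in V}|(K-K')(v)|
\leq-N/4 .
\]
If $K'=K$ and $\y\neq\x_i$, then $i=O(1)$, so some coordinate was changed as
in (a). Taking $j_v=m$ gives $\gr_\eps(\widehat\y)\leq O(1)-2m\leq-N/4$.

\emph{Central generators.} Modulo all the variables, the coefficient of
$\widehat{\x'_{i(\x')}}$ in $\Psi(\x)$ counts triangles $\psi$ of class $K$
that miss every basepoint. We can write the domain of such a triangle as
\[
\psi=\phi+\psi(\x',i(\x'))+\mathcal P,
\]
where $\phi\in\pi_2(\x,\x')$ is a domain for $(\alpha,\gamma)$, and
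$\mathcal P$ is a periodic domain supported in the thin strips between the
$s_v$ and the $s_v'$. Every region of $(\alpha,\gamma)$ has points outside
the annuli and the strips. So if $\psi\geq0$, then $\phi$ is nonnegative and
misses the basepoints. By weak admissibility, the existence of such a $\phi$
defines a partial order on the generators, and $\x=\x'$ forces $\phi=0$. In
that case $\mathcal P=0$ too, since a nonzero $\mathcal P$ is negative on a
whole thin bigon, which the small triangle does not cover.

The matrix in question is thus triangular, with $\pm1$ on the diagonal.
Hence the elements $\Psi(\x)$ and the non-central $\widehat\y$ form a basis
of $C'$. So $\Psi$ is injective, and its cokernel in $C'$ lies in mean
gradings at most $-N/4$.
\end{proof}

\section{Lattice homology}
\label{sec:lattice}

Let $[K,E]$, for $K$ characteristic and $E\subset V$, be the cube with
vertices $K+2\sum_{v\in I}v^*$, $I\subset E$. The cubes with $K$ restricting
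to $\s$ form a decomposition of $\R^n$. Let $\LL[K,E]$ be the free abelian
group generated by the functions $g\colon\{0,1\}^A\to\Q$ such that, for each
vertex $K'$ of the cube,
\[
\eps\longmapsto\tfrac12\Big(q\big(K'+2\textstyle\sum_a\eps_aa^*\big)-g(\eps)\Big)
\]
is an affine function with nonnegative integer values. The variables $P_a$
and $Q_a$ act by subtracting $2(1-\eps_a)$ and $2\eps_a$ from $g$. We put
$\gr_\eps(g)=g(\eps)+|E|$. The group of a cube is contained in the group of
each of its faces. We define $\LL(\Gamma,\s)$ to be the product of the
$\LL[K,E]$, taken in each multidegree, with the cubical boundary map and its
usual signs. It is an integral analogue of the link lattice complex of
\cite{BLZ}.

Suppose that $G$ is negative definite and $A=\{v_0\}$. The product is then a
direct sum, and $\LL[K,E]$ is free over $\Z[P,Q]$ on one generator. Its
gradings $\gr_0$ and $\gr_1$ are the Maslov gradings of $[K,E]$ and of
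$[K+2v_0^*,E]$ in \cite{OSSknot}, and $\frac12(\gr_0-\gr_1)$ is the
Alexander grading defined there; compare \cite{NC}. Setting $Q=1$ and $P=U$
gives $\mathbb{CF}^-(G,\s)$, and the powers of $Q$ record the Alexander
filtration.

\subsection{Model sheaves}

For any integer function $\omega$ on the points of $B$, let
$\cH(\omega)_\sigma\subset\Z[U^{\pm1},T_v^{\pm1}]$ be spanned by the
$U^cT^b$ with
\[
c+b\cdot j+\omega(j)\geq0\qquad\text{for all }j\in\sigma.
\]
All the $U_v$ act as $U$. For the functions considered below this is a
sheaf, with zero differential.

Let $e$ be an edge joining $u$ and $v$, and consider $\cH(j_uj_v)$ on
$\cX_u\times\cX_v$. On a unit square, record a monomial by the values of
$c+b\cdot j+j_uj_v$ at the corners $00,10,01,11$. The monomials
$g_1=(0,0,0,1)$ and $g_2=(1,0,0,0)$ generate, because one of the two outer
values is always positive. They satisfy
\begin{equation}\label{eq:hopf}
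P_ug_1=Q_vg_2,\qquad P_vg_1=Q_ug_2 .
\end{equation}
The matrix of these relations has determinant $\pm(U_u-U_v)$. Its cokernel
is therefore torsion free of rank one over the hypersurface $U_u=U_v$. So
\eqref{eq:hopf} gives a free resolution $F_1\to F_0$, with both terms of
rank two. For $-j_uj_v$ we interchange $P_v$ and $Q_v$. On a smaller cube the
module is cyclic, with the single relation $U_u-U_v$.

For $\omega=\pm j_uj_v+f$ with $f$ separable, let $\cM(\omega)$ be the
pullback of $\cH(\pm j_uj_v)$ to $\cX$, tensored with $\cO(f)$. For
separable $\omega$ put $\cM(\omega)=\cO(\omega)$. In both cases, setting all
the $U_{v'}$ equal gives a surjection $\pi\colon\cM(\omega)\to\cH(\omega)$.

\begin{lem}\label{lem:tensor}
Let $\omega_0$ be separable, and let $\omega_i$ be of the above form for the
edge $e_i$. The derived tensor product of
$\cM(\omega_0),\dots,\cM(\omega_r)$ is $\cH(\omega_0+\dots+\omega_r)$.
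\end{lem}

\begin{proof}
Tensoring with a line bundle adds a separable function, so we may ignore the
separable parts. Add the edges one at a time, and let the new edge join the
old vertex $u$ to the new vertex $v$. On a cube $\sigma$, the part of
$\cH(\pm j_uj_v)$ of weight $b_v$ is the line bundle $\cO(f_u)$ on $\cX_u$,
where
\[
f_u(j_u)=\min_{j_v\in\sigma_v}(\pm j_uj_v+b_vj_v).
\]
Thus the new factor is flat over $\cX_u$. In weight $b_v$, tensoring with it
replaces $\cH(\omega)$ by $\cH(\omega+f_u)$. This is the part of weight
$b_v$ of $\cH(\omega\pm j_uj_v)$.
\end{proof}

The next lemma is the only place where an obstruction has to be computed.

\begin{lem}\label{lem:lift}
Let $\omega$ be separable, or of the form $\pm j_uj_v+f$ with $f$ separable.
If $\cN$ is a sheaf with $H_*(\cN)=\cH(\omega)$, then
$\pi\colon\cM(\omega)\to H_*(\cN)$ is induced by a morphism
$\cM(\omega)\to\cN$.
\end{lem}

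\begin{proof}
Write $\cM=\cM(\omega)$. Let $\cN^\infty$ be the sheaf obtained from $\cN$
by inverting all variables. Its homology is $\Z[U^{\pm1},T^{\pm1}]$. After
this localization $\cM$ becomes $R$ or $R/(U_u-U_v)$. Since $U_u-U_v$
annihilates the homology, $\pi$ is induced by a morphism $\cM\to\cN^\infty$.

Let $\mathcal K$ be the cone of $\cN\to\cN^\infty$. Its homology is
$\overline\cH=\Z[U^{\pm1},T^{\pm1}]/\cH(\omega)$. It suffices to show that
every morphism $\cM\to\mathcal K$ vanishes. These morphisms form the
homology, in degree and weight zero, of the \v Cech complex \eqref{eq:cech}
of the local complexes
$\mathrm{RHom}_{R_\sigma}(\cM_\sigma,\mathcal K_\sigma)$. Let $E_d(\sigma)$
be the homology of the local complex in degree $d$ and weight zero.

The generators of $\cM_\sigma$ map to elements of top degree in their
weights in $\cH(\omega)_\sigma$. So do the two sides of the relations
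\eqref{eq:hopf}. A map of weight zero to $\overline\cH$ sends each of these
elements to a multiple of $U^{-k}$ times its image under $\pi$, with
$k\geq1$. We get the following groups.
\begin{itemize}
\item If $\omega$ is separable, then $E_{2k}(\sigma)=\Z$ for $k\geq1$.
\item If $\cM_\sigma$ has the single relation $U_u-U_v$, then
$E_{2k}(\sigma)=E_{2k+1}(\sigma)=\Z$ for $k\geq1$.
\item If $\sigma_u$ and $\sigma_v$ are both edges, then
$\Hom(F_0,\overline\cH)\to\Hom(F_1,\overline\cH)$ is a sum over $k\geq1$ of
maps $\Z^2\to\Z^2$, $(x,y)\mapsto(x-y,x-y)$, from degree $2k$ to degree
$2k-1$. So $E_{2k}(\sigma)=E_{2k-1}(\sigma)=\Z$ for $k\geq1$.
\end{itemize}
All other groups vanish. In every case $E_{2k}$ is generated by
$U^{-k}\pi$, so it is a constant coefficient system on $B$. The \v Cech
cohomology of a constant system lies in codimension zero. This settles the
separable case.

In the other case, restriction in any direction other than $u$ and $v$ is an
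isomorphism on every $E_d$. Hence the \v Cech cohomology of $E_d$ lies in
codimension at most $2$, and for $d\geq3$ it has total degree at least $1$.
The system $E_2$ is constant, so it contributes only in total degree $2$.
The system $E_1$ is supported on the cubes for which $\sigma_u$ and
$\sigma_v$ are edges, so it contributes only in total degree $1$. Thus there
is nothing in total degree zero.
\end{proof}

\section{Comparing the two theories}
\label{sec:compare}

We now show that $\cC(\alpha,\beta)$ is one of the model sheaves. We first
attach a sheaf to a single edge $e$, joining $u$ and $v$.

Let $\beta''$ be $D_e\beta$, moved into admissible position by an isotopy
missing the basepoints. Before this isotopy, the two systems cross the arcs
$\rho_{v'}$ in the same way. So the periodic domains of $(\beta'',\beta)$
have constant multiplicity on each cluster, and the construction of
Section~\ref{ss:sheaves} applies in the torsion spin$^c$ structure.

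We use a local system to remove the contribution of the $S^1\times S^2$
summands. Mark a point on each curve $\beta''_{v'}$, $v'\in V$. For a domain
$\phi$, let $\tau(\phi)\in\Z^V$ list the multiplicities of $\partial\phi$ at
the marked points. Let $\mathcal E$ be the group of all functions
$\xi\colon\Z^V\to\Z$. Let $\cN_e$ be $\cC(\beta'',\beta)$ with coefficients
in $\mathcal E$, where a disk $\phi$ acts by
$\xi\mapsto\xi(\,\cdot+\tau(\phi))$. The number $\tau(\phi)_{v'}$ is the
difference of the multiplicities at two additional points of the $v'$-th
cluster, so (H1) covers these coefficients. The orientation of
$(\beta'',\beta)$ is not unique, and we allow any choice.

\begin{lem}\label{lem:edge}
We have $H_*(\cN_e)=\cH(\pm j_uj_v+f)$ for some separable $f$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:diagram}(3), on a top-dimensional cube we may compute with
the following diagram. Start with the genus zero diagram of the Hopf link.
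It has two circles meeting in four points, four bigons containing one
basepoint each, and two rectangles. Inside one rectangle place, for every
other vertex $v'$, two small circles meeting in two points, with the two
basepoints of $v'$ in the intersection of their disks. In the same rectangle
attach $n$ handles, each carrying two parallel curves meeting in two points.
After a change of basis, $\tau$ is measured along these curves.

Let $\nu(\phi)$ be the sum of the multiplicities of $\phi$ at two points,
one in each rectangle and away from the added curves. On periodic domains,
$2\nu$ equals the total multiplicity at the four basepoints of the Hopf
link. So the complex has a filtration, finite in each degree and weight,
whose associated graded differential counts the classes with $\nu=0$. The
nonnegative classes of index one with $\nu=0$ are embedded bigons, and each
counts $\pm1$. Up to signs, the associated graded complex is thus the tensor
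product of the following complexes:
\begin{itemize}
\item the resolution $F_1\to F_0$ of \eqref{eq:hopf};
\item for each $v'\neq u,v$, a two-term complex with differential
$P_{v'}Q_{v'}$ (the two bigons without basepoints cancel, since
$\partial^2=0$);
\item the Koszul complex of $n$ operators $t_k\pm1$ on $\mathcal E$, where
the $t_k$ are the coordinate shifts.
\end{itemize}
The homology of the last complex is $\Z$. It lies in top degree and is
generated by a character $\chi\colon\Z^V\to\{\pm1\}$.

The homology of the associated graded complex therefore lies in degrees of
one parity, so the spectral sequence collapses. It is free over $\Z[U_u]$,
with one generator in each weight. Up to an overall shift of degree and
weight, these generators have the same degrees as those of
$\cH(\pm j_uj_v)$. The same is then true of the homology of the complex, on
which all the $U_{v'}$ act equally by (H1). So this homology embeds in its
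localization, and it is $\cH(\omega)_\sigma$, where $\omega$ is $\pm j_uj_v$
plus an affine function on $\sigma$.

These functions agree on common faces, and the sign is the same on all
cubes. Hence $\omega\mp j_uj_v$ has vanishing mixed second differences on
$B$, which means that it is separable.
\end{proof}

\begin{prop}\label{prop:product}
For $0\leq i\leq r$ there are a derived tensor product
$\cT_i=\cM(\omega_0)\otimes\dots\otimes\cM(\omega_i)$, with the $\omega_k$ as
in Lemma~\ref{lem:tensor}, and a morphism
$\Phi_i\colon\cT_i\to\cC(\alpha^i,\beta)$ with the following property. At
every point $j$ of $B$, it sends the generator of the cyclic module
$(\cT_i)_j$ to a generator of the homology of $\cC(\alpha^i,\beta)_j$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:diagram}(1) and (H2), the homology of
$\cC(\alpha^0,\beta)$ is $\cH(\omega_0)$ with $\omega_0$ separable.
Lemma~\ref{lem:lift} then gives $\Phi_0$.

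For the inductive step let $e=e_i$. The diffeomorphism $D_e$ fixes the
basepoints, so it identifies $\cC(\alpha^{i-1},\beta)$ with
$\cC(\alpha^i,\beta'')$. Make the triple $(\alpha^i,\beta'',\beta)$
admissible by isotopies missing the basepoints, and orient it as in (H1).
The pair $(\alpha^i,\beta'')$ presents $S^3$, so $\tau$ vanishes on its
periodic domains. Choose vectors $\tau(\x)$ such that
$\tau(\phi)=\tau(\x')-\tau(\x)$ for $\phi\in\pi_2(\x,\x')$. Define
\[
\x\cdot(\y\otimes\xi)=
\sum_{\z}\ \sum_{\substack{\psi\in\pi_2(\x,\y,\z)\\ \ind(\psi)=0}}
\#\mathfrak M(\psi)\;\xi\big(\tau(\psi)+\tau(\x)\big)
\prod_{v'}U_{v'}^{n_{p_{v'}(0)}(\psi)}\,\z .
\]
Because $\tau$ is additive and vanishes on boundary degenerations, the usual
count of ends shows that this product is a chain map.

The 4-manifold of the triple is the complement of a neighbourhood of a wedge
of circles in $S^3\times[0,1]$, so any two of these triangles differ by
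disks. We may therefore normalize the $f^\z$ so that
\[
n_{p_{v'}(k)}(\psi)-n_{p_{v'}(0)}(\psi)
=f^\z_{v'}(k)-f^\x_{v'}(k)-f^\y_{v'}(k)
\]
for all of them. Positivity of multiplicities now shows that the product is
a morphism of sheaves
\[
\cC(\alpha^i,\beta'')\otimes\cN_e\longrightarrow\cC(\alpha^i,\beta).
\]
The first factor is a finite complex of line bundles, so this tensor product
is the derived one. Lemmas~\ref{lem:edge} and~\ref{lem:lift} give a morphism
$\cM(\omega_i)\to\cN_e$. Tensor it with $\Phi_{i-1}$ and compose with the
product to get $\Phi_i$.

It remains to look at a point $j$. The curve $c_e$ bounds a disk in the
$\beta$-handlebody, so $\beta''$ and $\beta$ are related by isotopies and
handleslides missing $p(j)$. The generator of $H_*(\cN_e)_j$ is
$\Theta\otimes\chi$. Here $\chi$ is the character found in the proof of
Lemma~\ref{lem:edge}, and $\Theta$ is the top generator of the untwisted
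complex for the orientation modified by $\chi\circ\tau$. Multiplication by
$\Theta\otimes\chi$ is the ordinary triangle map for the modified
orientation, up to signs of the basis elements $\x$. By (H1) it is a
homotopy equivalence, so it takes a generator to a generator.
\end{proof}

\begin{prop}\label{prop:formal}
The morphism $\Phi_r$ is a quasi-isomorphism. Thus $\cC(\alpha,\beta)$ is
equivalent to $\cH(\omega)$, where $\omega$ is a separable function plus a
sum of terms $\pm j_uj_v$, one for each edge of $\Gamma$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:tensor} we have $\cT_r=\cH(\omega)$, and by
Proposition~\ref{prop:product} the map $\Phi_r$ is a quasi-isomorphism at
every point $j$. Fix a top-dimensional cube $\sigma$. There $\cT_r$ is
resolved by the tensor product $\mathbf F$ of the $r$ complexes $F_1\to F_0$.
This complex has $4^r$ generators, and its differential is linear in the
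$P_v,Q_v$.

On $\sigma$, the target is the link Floer complex of $L_\Gamma$. We compute
it with the connected sum of $r$ genus zero diagrams of the Hopf link, and
call the result $\mathbf D$. It too has $4^r$ generators. Represent $\Phi_r$
by a chain map $\Phi\colon\mathbf F\to\mathbf D$.

Modulo $2$, the K\"unneth formula (\cite[Theorem~11.1]{OSlinks},
\cite{ZemCS}) and Lemma~\ref{lem:tensor} show that the homology of
$\mathbf D$ is $\cH(\omega')_\sigma\otimes\F$ for some function $\omega'$.
Such a module is the intersection of its localizations at the corners of
$\sigma$. Since $\Phi$ is a quasi-isomorphism at the corners, it is a
quasi-isomorphism modulo $2$. The complex $\mathbf F$ is minimal and the
ranks are equal, so $\Phi$ is an isomorphism modulo $2$. In particular the
generators of $\mathbf F$ and $\mathbf D$ have the same degrees and weights.

Grade by the average of the Maslov gradings at two opposite corners of
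$\sigma$. Each variable has grading $-1$, and all the generators have the
same grading. Hence the differential of $\mathbf D$ is linear, and $\Phi$ is
a square matrix of integers.

Suppose that this matrix has a nonzero kernel modulo a prime $p$. Write the
differential of $\mathbf F$ as
$\sum_v(P_v\partial'_v+Q_v\partial''_v)$, with constant matrices
$\partial'_v$ and $\partial''_v$. As $\Phi$ is a chain map, these matrices
preserve the kernel. They lower the degree in the resolution, so any product
of more than $r$ of them is zero. The kernel therefore contains a nonzero
vector $x$ annihilated by all of them. This $x$ is a cycle, and it is not a
boundary because $\mathbf F$ is minimal. Its class in
$\cH(\omega)_\sigma\otimes\Z/p\Z$ remains nonzero at a corner of $\sigma$,
where $\Phi$ is a quasi-isomorphism. This contradicts $\Phi(x)=0$. So
$\det\Phi=\pm1$, and $\Phi$ is an isomorphism.
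\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Write $\LL=\LL(\Gamma,\s)$. Consider the box with vertices
$K+2\sum_{v\in V}j_vv^*$, $|j_v|\leq m$. Let $\LL_m$ be the quotient of
$\LL$ formed by the cubes that lie in this box and not in its boundary. Then
$\LL$ is the inverse limit of the $\LL_m$.

Normalize $\cC$ as in Theorem~\ref{thm:surgery}. Since this only twists it
by a line bundle, Proposition~\ref{prop:formal} identifies it with a sheaf
$\cH(\omega)$. At a point $j$, the generator of $\cH(\omega)$ corresponds to
the generator of $\HF^-(S^3,p(j))$, which has $\gr_j=0$. By
\eqref{eq:grading}, a monomial $U^cT^b$ with $b_v=0$ for $v\in V$ therefore
has $\gr_\eps=g(\eps)+n$, where
\[
g(\eps)=q(K_j)-2\big(c+b\cdot j+\omega(j)\big)
\]
for any $j$ over $\eps$. No two vertices of $A$ are adjacent, so $\omega$ is
affine in $\eps$ when the other coordinates are fixed. Thus
$U^cT^b\mapsto g$ is a bijection from the monomials of $\cH(\omega)_\sigma$
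with these weights to the generators of the corresponding group
$\LL[K',E]$. The cube $\sigma$ has codimension $n-|E|$, so the gradings
match. Hence $\mathbf C_m(\cH(\omega))=\LL_m$.

Let $C=\CFL(Y_G,L,\s)$, a finitely generated free complex over $S$. By (H2)
it is equivalent over $S$ to $\CFL(\alpha,\gamma,\s)$. For large $N$,
Theorem~\ref{thm:surgery} now gives maps $C\to\LL_N$ and $C\to\LL_{N-1}$
that are compatible with the projection and are isomorphisms on homology in
mean gradings above $-N/4$. So the projection $\LL_N\to\LL_{N-1}$ is an
isomorphism on homology in this range, for all large $N$. The projections
are surjective, and hence the same is true of $\LL\to\LL_N$.

Once $-N/4+1$ is below the mean gradings of all the generators of $C$, every
map from $C$ to the cone of $\LL\to\LL_N$ is null-homotopic. Then
$C\to\LL_N$ lifts to a map $\lambda_N\colon C\to\LL$, whose cone has no
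homology above $-N/4+1$.

Let a hat denote the tensor product with the Koszul complex of all the $P_a$
and $Q_a$. The generators of this Koszul complex have mean grading zero, so
the cone of $\widehat\lambda_N$ has no homology above $-N/4+1$ either.
Letting $N$ grow, we see that $H_*(\widehat\LL)$ and $H_*(\widehat C)$ are
isomorphic in each grading. In particular both vanish below some fixed
grading, and so $\widehat\lambda_N$ is a quasi-isomorphism for large $N$.

The homology of the cone of $\lambda_N$ is bounded above in mean grading. If
it were nonzero, its top part would survive in the cone of
$\widehat\lambda_N$, because each variable lowers the mean grading. Hence
$\lambda_N$ is a quasi-isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $A=\{v_0\}$. As $G$ is negative definite, $\LL(\Gamma,\s)$ is a free
$\Z[P,Q]$-complex, bounded above in mean grading. The quasi-isomorphism of
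Theorem~\ref{thm:links} is therefore a bigraded homotopy equivalence.
Setting $Q=1$ and $P=U$ turns it into a Maslov graded, filtered homotopy
equivalence over $\Z[U]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Join a new unframed vertex to one vertex in each component of $G$, apply
Theorem~\ref{thm:main}, and forget the filtration. This gives a homotopy
equivalence $\CF^-(Y_G,\s)\simeq\mathbb{CF}^-(G,\s)$ over $\Z[U]$, and hence
the first statement. Up to the usual regrading, the graded $\Z$-duals of
these complexes are $\CF^+(-Y_G,\s)$ and N\'emethi's lattice cochain
complex. This gives the second statement.
\end{proof}

\end{document}
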